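\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Rigidity of trajectories in Coulomb flows]{Optimal rigidity of particle trajectories in the mean-field limit of Coulomb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles on a torus that obey a first-order mean-field law with an unregularized Coulomb singularity and start from independent positions. We ask how far the worst particle strays from its mean-field characteristic.

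In two dimensions we show that this distance is $(\sigma(t)+o(1))N^{-1/2}\log N$, with an explicit constant $\sigma(t)$, for as long as the limit equation has a smooth solution. The result holds for every odd kernel of Coulomb homogeneity, and so covers point vortices, attracting and repelling charges, and gliding edge dislocations. For the three-dimensional Coulomb gradient flow we show that the distance is $N^{-1/3}$ up to powers of $\log N$. Both results rest on deterministic estimates that assume nothing about the energy or the separation of the initial configuration.
\end{abstract}

\maketitle

\section{Introduction}

A mean-field equation describes a large particle system by letting every particle follow a characteristic of one smooth velocity field. For Lipschitz interactions this picture is justified particle by particle, by Gronwall's inequality. For Coulomb interactions the mean-field limit is also known, but the available estimates concern the empirical measure, finitely many particles, or an average over all of them.

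Such estimates do not control exceptional particles, and a random sample contains many natural candidates. In the plane, the closest two of $N$ independent points are at distance of order $1/N$, so that their mutual interaction is as strong as the mean field. In space it is much stronger. Methods that follow individual trajectories have therefore needed a cut-off, initial positions on a grid, or a singularity weaker than the Coulomb one.

In this paper we determine the largest distance between a particle and its characteristic, for independent initial positions and without cut-off.

\subsection{Setup}
Let $\T^d=\R^d/\Z^d$ with $d\in\{2,3\}$. The kernel $K:\T^d\to\R^d$ is odd and smooth away from the origin, and we set $K(0)=0$. We assume that near the origin $K$ is the sum of a smooth function and an odd function $K_0\in C^\infty(\R^d\setminus\{0\};\R^d)$ which is homogeneous of degree $1-d$.

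For $d=2$ we assume nothing more. Examples are
\[
K_0(x)=\frac{x^\perp}{2\pi|x|^2},\qquad K_0(x)=\pm\frac{x}{2\pi|x|^2},\qquad K_0(x)=\frac{x_1(x_1^2-x_2^2)}{|x|^4}\,e_1,
\]
which describe point vortices, repelling or attracting charges, and edge dislocations confined to their slip planes. For $d=3$ we consider only the repulsive gradient flow: $K=-\nabla g$ with $-\Delta g=\delta_0-1$, so that $K_0(x)=x/(4\pi|x|^3)$.

The particles are absolutely continuous curves such that, for a.e.\ $t\in[0,T]$,
\begin{equation}\label{ode}
\dot x_i=\frac1N\sum_{j=1}^N K(x_i-x_j),\qquad x_i(0)=a_i,\qquad i=1,\dots,N.
\end{equation}
The points $a_i$ are distinct. For $d=3$ the energy decreases, so the solution is smooth and has no collisions. For $d=2$ collisions are allowed, and our results hold for every solution of \eqref{ode}.

We fix a solution $\rho\in C^\infty([0,T]\times\T^d)$ of the mean-field equation
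\begin{equation}\label{pde}
\partial_t\rho+\Div(\rho u)=0,\qquad u=K*\rho,
\end{equation}
such that each $\rho_t$ is a probability density, and we denote by $X_t$ the flow of $u$. We set
\[
\mu_t:=\frac1N\sum_{i=1}^N\delta_{x_i(t)},\qquad \nu_t:=\mu_t-\rho_t,\qquad
\D_N(t):=\max_{1\le i\le N}|x_i(t)-X_t(a_i)|.
\]

\subsection{The largest deviation from the characteristics}
Let $d=2$. We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$, and recall that this transform preserves the class of functions on $\R^2$ that are homogeneous of degree $-1$ and smooth away from the origin. The symbol $\omega(\xi):=i\xi\cdot\hat K_0(\xi)$ of $\Div K_0$ is real, even, and homogeneous of degree zero.

For $a\in\T^2$ let $F_s:=\nabla X_s(a)$ and $\bar\rho_s:=\rho_s(X_s(a))$. We define a vector field $H_{t,a}$ in the above class by
\begin{equation}\label{def:H}
\hat H_{t,a}(\xi):=\int_0^t\exp\Big(-\int_0^s\bar\rho_\tau\,\omega(F_\tau^{-T}\xi)\,d\tau\Big)\frac{F_tF_s^{-1}}{\det F_s}\,\hat K_0(F_s^{-T}\xi)\,ds,
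\end{equation}
and we set
\begin{equation}\label{def:sigma}
v(t,a,e):=\rho_0(a)\int_{S^1}(e\cdot H_{t,a})^2\,d\mathcal H^1,\qquad
\sigma(t):=\max_{a\in\T^2,\ |e|=1}v(t,a,e)^{1/2}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{th:plane}
Let $d=2$, and let $a_1,\dots,a_N$ be independent with density $\rho_0$. Then for every $t\in[0,T]$
\[
\frac{\sqrt N}{\log N}\,\D_N(t)\to\sigma(t)\qquad\text{in probability, as }N\to\infty.
\]
Moreover, $\frac{\sqrt N}{\log N}\max_{[0,T]}\D_N\to\max_{[0,T]}\sigma$ in probability.
\end{theorem}

The exceptional events depend only on the initial positions, and not on the choice of a solution of \eqref{ode}. Since $H_{t,a}=tK_0+O(t^2)$ on $S^1$, we have $\max\sigma>0$ unless $K_0=0$.

For point vortices $\omega=0$, and $H_{t,a}(w)=\int_0^tF_tF_s^{-1}K_0(F_sw)\,ds$. For the uniform state $\rho\equiv1$ we find
\[
\sigma(t)=\frac{t}{\sqrt{4\pi}}\quad\text{for vortices},\qquad
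\sigma(t)=\frac{1-e^{-t}}{\sqrt{4\pi}}\quad\text{for repelling charges}.
\]
Adding a constant to a periodic vorticity does not change the velocity. Hence, up to a rescaling of time, the theorem applies to every smooth periodic Euler flow with zero mean velocity.

In three dimensions we identify the exponent.

\begin{theorem}\label{th:space}
Let $d=3$, and let $a_1,\dots,a_N$ be independent with density $\rho_0$. There is a constant $C$ such that, with probability tending to one,
\[
N^{-1/3}(\log N)^{-C}\le\max_{[0,T]}\D_N\le N^{-1/3}(\log N)^{C}.
\]
\end{theorem}

\subsection{A deterministic local law}
Both theorems rely on an estimate for the density of the particles around every point and at every scale. We fix an even function $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$, $\eta(0)>0$ and $\int\eta=1$, and we set $\eta_r:=r^{-d}\eta(\cdot/r)$.

\begin{defin}
A probability measure $\mu$ is \emph{$\ell$-close} to a density $\rho$ if
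\[
\|\eta_r*(\mu-\rho)\|_{\infty}\le \ell/r\qquad\text{for every }r\in[\ell,\tfrac14].
\]
\end{defin}

The condition is empty for $\ell>\frac14$. Independent samples satisfy it with $\ell$ of order $(\log N/N)^{1/d}$, see Lemma~\ref{lem:iid}.

\begin{theorem}\label{th:det}
Let $\mu_0$ be $\ell$-close to $\rho_0$, with $\ell\le\frac14$, and let $k:=2+N\ell^d$. The following hold for every $t\in[0,T]$, with constants independent of $N$, $\ell$, and the configuration.
\begin{enumerate}
\item If $d=2$, then $\mu_t$ is $C\ell$-close to $\rho_t$, and $\D_N(t)\le C_\theta\,\ell\,(\log(1/\ell)+k^\theta)$ for every $\theta>0$.
\item If $d=3$, then $\mu_t$ is $k^C\ell$-close to $\rho_t$, and $\D_N(t)\le k^C\ell\log(1/\ell)$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}
We split the interaction at the smallest scale $\delta$ at which the local law holds. The long-range part is a Lipschitz velocity field. The short-range part can be arbitrarily large, and the main difficulty is to show that it cannot carry a particle far.

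In the plane the margin is small. A disc of radius $\delta$ contains $k\sim\log N$ particles, and the quantity that we want to compute is of order $\delta\sqrt k$. We bound the short-range displacement by $\delta k^\theta$, for every $\theta>0$, by an induction on the number of particles (Lemma~\ref{lem:exit}). The long-range displacement is, to leading order, a linear function of the initial fluctuation. It is logarithmically correlated in the starting point, and its maximum produces the constant $\sigma(t)$.

In space, even the local law requires a bound on the short-range energy, which our hypothesis does not provide. We show that the dynamics creates such a bound on time average, with a loss $\log k$ (Proposition~\ref{prop:virial}). This loss is small enough to reach any finite time.

\subsubsection{Related work}
Goodman, Hou and Lowengrub \cite{GHL} proved convergence of point-vortex trajectories that start on a grid. Hauray \cite{Hauray} obtained stability in the $\infty$-Wasserstein distance for kernels of size $|x|^{-\alpha}$ with $\alpha<d-1$, under a separation condition. H\"ofer and Schubert \cite{HS} extended this approach to independent data for non-attractive kernels with $\alpha<\frac13$ if $d=2$, and $\alpha<\frac{d-1}2$ if $d\ge3$. The present paper treats $\alpha=d-1$.

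At this singularity the mean-field limit has been proved by compactness \cite{Schochet}, by relative entropy \cite{JW}, and by the modulated energy method \cite{Duerinckx,Serfaty}; see \cite{RS} for sharp rates. For gradient flows the last method also gives mean-square bounds on the trajectories, even for merely bounded densities \cite{JQWZ}. Gaussian fluctuations at the macroscopic scale are studied in \cite{WZZ,DJ}. Mean-square trajectory bounds for the second-order Coulomb system are obtained in \cite{HL}.

Comparing mollifications of $\mu_t$ and $\rho_t$ on a whole range of scales is the idea of Nguyen and Serfaty \cite{NS}. They treat kernels without potential structure, on the full lifespan for Coulomb singularities in low dimension and for short times in higher dimension. The first assertion of Theorem~\ref{th:det}(1) should be regarded as a variant of their estimate. To our knowledge, the bounds on $\D_N$ and the three-dimensional local law on the full lifespan are new.

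Theorem~\ref{th:plane} is a dynamical counterpart of the optimal rigidity of eigenvalues established by Claeys, Fahs, Lambert and Webb \cite{CFLW}. Our proof uses several known devices. The symmetrization of the quadratic term goes back to Delort and Schochet \cite{Delort,Schochet}. Bounding the flux of mass through annuli is familiar from vortex confinement \cite{MP}. The functional in Proposition~\ref{prop:virial} is modelled on interaction Morawetz estimates \cite{CKSTT}, and the positivity over triples is in the spirit of \cite{Melnikov}. For the lower bound on the maximum we use Kistler's multiscale second moment method \cite{Kistler}.

\subsubsection{Extensions and open questions}
We do not determine the power of the logarithm in Theorem~\ref{th:space}, and our exponent depends on $T$. We also have no result for $d\ge4$. There the argument of Proposition~\ref{prop:virial} does not exclude concentration along curves, which would cost a power of $k$ instead of a logarithm. In the plane it would be interesting to find the next term in the expansion of $\D_N$.

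\subsection{Notation}
We write $|x-y|$ for the distance on the torus and $B_r(x)$ for open balls. The constants $C,c>0$ may depend on $K$, $\rho$, $T$, and the fixed cut-off functions; other dependences are indicated. We fix an even $\chi\in C_c^\infty(B_1;[0,1])$ with $\chi=1$ on $B_{1/2}$, and for $r\le\frac14$ we set
\[
K^{<r}:=\chi(\cdot/r)K,\qquad K^{>r}:=K-K^{<r}.
\]
Finally, $\B_r(z)$ is the set of $\phi\in C^3(\T^d)$ that vanish outside $B_r(z)$ and satisfy $|\nabla^m\phi|\le r^{-d-m}$ for $0\le m\le3$.

\section{Definitions and preliminaries}

In this section the time is fixed and omitted from the notation.

\subsection{Consequences of the local law}

\begin{lemma}\label{lem:test}
Let $\mu$ be $\delta$-close to $\rho$, with $\delta\le\frac14$.
\begin{enumerate}
\item We have $\mu(B_r(x))\le Cr^d$ for all $x$ and all $r\ge\delta$.
\item Let $\delta\le s\le\min\{R,\frac14\}$. If $\psi\in C^2(\T^d)$ vanishes outside a ball of radius $R$ and $|\psi|+s^2|\nabla^2\psi|\le A$, then
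\begin{equation}\label{test}
\Big|\int\psi\,d\nu\Big|\le CAR^d\,\frac\delta s.
\end{equation}
\item For $\delta\le r\le\frac14$ and $m=1,2$,
\begin{equation}\label{far}
|\nabla^mK^{>r}*\nu|\le \frac{C\delta}{r^m},\quad |K^{>r}*\nu|\le C\delta\log\frac1r,\quad |(K^{>\delta}-K^{>r})*\nu|\le C\delta\log\frac{2r}\delta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\eta_\delta*\mu\le C$, from $\eta(0)>0$, and from a covering argument.

For Part (2), let $s_j:=2^{-j}s$ and choose $n$ with $s_n\in[\delta,2\delta)$. Then
\[
\psi=\eta_s*\eta_s*\psi+\sum_{j=1}^n(\eta_{s_j}+\eta_{s_{j-1}})*(\eta_{s_j}-\eta_{s_{j-1}})*\psi+(\psi-\eta_{s_n}*\eta_{s_n}*\psi).
\]
Since $\eta$ is even, $\|(\eta_{s_j}-\eta_{s_{j-1}})*\psi\|_1\le CAR^d4^{-j}$, and the last term is bounded by $CA(\delta/s)^2$. We use Part (1) for the last term, and in the others we move one convolution onto $\nu$. This bounds the integral by $CAR^d\big(\sum_{j=0}^n4^{-j}\delta/s_j+\delta^2/s^2\big)$, which gives \eqref{test}.

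For Part (3), call $\Gamma=K^{<s'}-K^{<s}$, with $s\le s'\le2s$, a \emph{piece of size $s$}. It is odd, vanishes outside $B_{2s}$, and satisfies $|\nabla^m\Gamma|\le C_ms^{1-d-m}$. By \eqref{test}, $|\nabla^m\Gamma*\nu|\le C\delta s^{-m}$ for $m=0,1,2$ and $s\ge\delta$. Now $K^{>r}-K^{>r'}$ is a sum of pieces of sizes $2^jr<r'$, $j\ge0$, and $K^{>1/4}$ is a fixed smooth function. Summing over the pieces we obtain \eqref{far}.
\end{proof}

\begin{lemma}\label{lem:iid}
If $a_1,\dots,a_N$ are independent with density $\rho_0$, then with probability tending to one $\mu_0$ is $\ell$-close to $\rho_0$, where $\ell:=C_0(\log N/N)^{1/d}$ and $C_0$ is a large constant.
\end{lemma}

\begin{proof}
The variables $\eta_r(x-a_i)$ and their variances are bounded by $Cr^{-d}$. For $r\ge\ell$, Bernstein's inequality gives
\[
\PP\big(|\eta_r*\nu_0(x)|>\ell/(2r)\big)\le2\exp(-cNr^{d-2}\ell^2)\le2\exp(-cN\ell^d).
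\]
The map $(x,r)\mapsto r\,\eta_r*\nu_0(x)$ has Lipschitz constant at most $N^C$ for $r\ge\ell$. We conclude by a union bound over a net of polynomial size.
\end{proof}

\subsection{The equation for the fluctuation}
Subtracting the weak forms of \eqref{ode} and \eqref{pde}, we obtain for a time-dependent test function $\phi$
\begin{equation}\label{weak}
\frac d{dt}\int\phi\,d\nu=\int\big(\partial_t\phi+u\cdot\nabla\phi+\A\phi\big)\,d\nu+Q(\phi),
\end{equation}
where
\[
\A\phi(y):=\int K(x-y)\cdot\nabla\phi(x)\,\rho(x)\,dx,\qquad Q(\phi):=\iint\nabla\phi(x)\cdot K(x-y)\,d\nu(x)\,d\nu(y).
\]
We write $Q^{<r}$ for the form $Q$ with $K$ replaced by $K^{<r}$. Given $\delta$, the short-range energy in a set $B$ is
\[
S(B):=\iint_{\{x\in B,\ 0<|x-y|<\delta\}}|x-y|^{2-d}\,d\mu(x)\,d\mu(y).
\]

\begin{lemma}\label{lem:Q}
Let $\mu$ be $\delta$-close to $\rho$, let $\delta\le r\le\frac14$, and let $\phi\in\B_r(z)$. Then
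\begin{equation}\label{AQ}
\Big|\int\A\phi\,d\nu\Big|\le C\frac\delta r,\qquad
|Q^{<r}(\phi)|\le C\frac{\delta^2}{r^2}\log\frac{2r}\delta+\frac{C}{r^{d+2}}\,S(B_{2r}(z)).
\end{equation}
If $d=2$, then moreover
\begin{equation}\label{Q2}
|Q(\phi)|\le C\frac{\delta^2}{r^2}\log\frac1\delta .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|K^{<r}\|_1\le Cr$, the part of $\A\phi$ generated by $K^{<r}$ satisfies the hypothesis of \eqref{test} with $s=r$, $R=2r$ and $A=Cr^{-d}$. The remaining part contributes $-\int\phi\Div(\rho\,K^{>r}*\nu)\,dx$, which is $O(\delta/r)$ by \eqref{far}.

Next we write $K^{<r}$ as the sum of $K^{<\delta}$ and at most $C\log(2r/\delta)$ pieces of sizes $s\in[\delta,r]$. A piece $\Gamma$ is odd, so its contribution to $Q^{<r}(\phi)$ is $\frac12\iint W\,d\nu\,d\nu$, where
\[
W(x,y):=(\nabla\phi(x)-\nabla\phi(y))\cdot\Gamma(x-y),\qquad |\nabla_x^m\nabla_y^nW|\le Cr^{-d-2}s^{2-d-m-n}\quad(m,n\le2).
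\]
By \eqref{test} in the variable $y$, the function $\psi(x):=\int W(x,y)\,d\nu(y)$ satisfies $|\psi|+s^2|\nabla^2\psi|\le Cr^{-d-2}s\delta$. It vanishes outside $B_{3r}(z)$, so a second application of \eqref{test} gives $|\int\psi\,d\nu|\le C\delta^2/r^2$.

For $K^{<\delta}$ the symmetrized kernel is bounded by $Cr^{-d-2}|x-y|^{2-d}$, and it vanishes unless $x\in B_{2r}(z)$ and $0<|x-y|<\delta$. We bound $|\nu|$ by $\mu+\rho$. By Lemma~\ref{lem:test}(1), the terms containing $\rho$ are at most $C\delta^2/r^2$. The term $\mu\otimes\mu$ gives the last term in \eqref{AQ}.

If $d=2$, then $S(B_{2r}(z))\le Cr^2\delta^2$ by Lemma~\ref{lem:test}(1). Finally, $Q(\phi)-Q^{<r}(\phi)=\int\nabla\phi\cdot(K^{>r}*\nu)\,d\nu$ is at most $C\delta^2r^{-2}\log(1/r)$ in modulus, by \eqref{far} and \eqref{test}.
\end{proof}

\section{Propagation of the local law}\label{sec:law}

In this section and the next we consider an interval $I=[t_0,t_1]\subset[0,T]$ and a number $\delta\le\frac1{100}$ such that
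\begin{equation}\label{standing}
\mu_t\text{ is $\delta$-close to }\rho_t\text{ for every }t\in I.
\end{equation}
We set $\kappa:=N\delta^d$ and $b:=K^{>\delta}*\mu$. By \eqref{far},
\begin{equation}\label{b}
\dot x_i=b(x_i)+K^{<\delta}*\mu(x_i),\qquad|\nabla b|\le C,\qquad|b-u|\le C\delta\log(1/\delta).
\end{equation}
We call the integral curves of $b$ \emph{guiding curves}, and we define
\[
\E(I):=\sup_z\ \delta^{-d-2}\int_IS_t(B_\delta(z(t)))\,dt,
\]
where $z$ ranges over the guiding curves. The flow of $b$ is uniformly bi-Lipschitz. Hence, for $r\ge\delta$, the ball $B_r(z(t))$ is covered throughout $I$ by the balls of radius $\delta$ around a fixed family of $C(r/\delta)^d$ guiding curves. It follows that
\begin{equation}\label{cover}
\int_IS_t(B_r(z(t)))\,dt\le Cr^d\delta^2\,\E(I).
\end{equation}

\begin{prop}\label{prop:step}
Assume \eqref{standing}. Let $z$ be a guiding curve, let $\delta\le r\le\frac14$ and $\phi\in\B_r(0)$, and set $\phi_t:=\phi(\cdot-z(t))$. Then
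\[
\Big|\int\phi_{t_1}\,d\nu_{t_1}-\int\phi_{t_0}\,d\nu_{t_0}\Big|\le C\frac\delta r\big(|I|+\E(I)\big).
\]
\end{prop}

\begin{proof}
Let $w:=u+K^{>r}*\nu-b(z)$. By \eqref{weak},
\[
\frac d{dt}\int\phi_t\,d\nu=\int w\cdot\nabla\phi_t\,d\nu+\int\A\phi_t\,d\nu+Q^{<r}(\phi_t).
\]
We have $w(z)=K^{<\delta}*\rho(z)-(K^{>\delta}-K^{>r})*\nu(z)$. Thus \eqref{far} gives $|\nabla^mw|\le Cr^{1-m}$ on $B_r(z)$ for $m\le2$, and the first integral is $O(\delta/r)$ by \eqref{test}. The other two terms are bounded by \eqref{AQ} and \eqref{cover}.
\end{proof}

For $d=2$, Lemma~\ref{lem:test}(1) gives $\E(I)\le C|I|$. In three dimensions we use the following substitute.

\begin{prop}\label{prop:virial}
Let $d=3$ and assume \eqref{standing}. For every $\e\in(0,c]$,
\[
\E(I)\le C\e+C\e^{-1}|I|\log(2+\kappa/\e).
\]
\end{prop}

\begin{proof}
Since there are no collisions, $\E(I)$ is finite. We fix a guiding curve $z$ and split the proof into three steps.

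\emph{Step 1. Rescaling.} Let $y_i:=(x_i-z)/\delta$ and $\tilde\mu:=\kappa^{-1}\sum_i\delta_{y_i}$. Then $\tilde\mu(B_5)\le C$, and by \eqref{b}
\begin{equation}\label{scaled}
\dot y_i=(\chi K_0)*\tilde\mu(y_i)+O(1)\qquad\text{whenever }y_i\in B_4.
\end{equation}
We set
\[
E_R:=\delta^{-5}S(B_{R\delta}(z))=\iint_{\{x\in B_R,\ 0<|x-x'|<1\}}\frac{d\tilde\mu(x)\,d\tilde\mu(x')}{|x-x'|}.
\]
By \eqref{cover}, $\int_IE_4\,dt\le C\E(I)$.

\emph{Step 2. A bound on triples.} Let $\zeta\in C_c^\infty(B_3;[0,1])$ be equal to $1$ on $B_2$, and define
\[
\Psi(x,y):=\zeta(x)\zeta(y)|x-y|,\qquad \mathcal M:=\iint\Psi\,d\tilde\mu\,d\tilde\mu\in[0,C].
\]
We use the conventions $\nabla_x\Psi(y,y)=0$, $n(x):=x/|x|$, and $n(0):=0$. By \eqref{scaled} and the oddness of $\chi K_0$,
\[
\dot{\mathcal M}=\iiint_{B_4^3}\big(\nabla_x\Psi(x,y)-\nabla_x\Psi(x',y)\big)\cdot(\chi K_0)(x-x')\,d\tilde\mu^{\otimes3}+O(1).
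\]
The function $x\mapsto\Psi(x,y)-\zeta(y)^2|x-y|=\zeta(y)(\zeta(x)-\zeta(y))|x-y|$ has a Lipschitz gradient, uniformly in $y$. We may therefore replace $\nabla_x\Psi(x,y)$ by $\zeta(y)^2n(x-y)$, at the cost of an error $CE_4$. With $p:=x-y$ and $p':=x'-y$ we have
\[
(n(p)-n(p'))\cdot(x-x')=(|p|+|p'|)(1-n(p)\cdot n(p'))\ge0.
\]
If $|x-x'|$ is the diameter of $\{x,x',y\}$, then $n(p)\cdot n(p')\le\frac12$, and this expression is at least $\frac12|x-x'|$. By the symmetry of $\tilde\mu^{\otimes3}$ we obtain $\dot{\mathcal M}\ge cP-CE_4-C$, where
\[
P:=\iiint_{B_2^3\cap\{0<\diam\le1/2\}}\diam\{x,x',y\}^{-2}\,d\tilde\mu^{\otimes3}.
\]
Consequently $\int_IP\,dt\le C(1+\E(I))$.

\emph{Step 3. From triples to pairs.} For $s=2^{-j}$, $j\ge2$, let $q_s(x):=s^{-1}\tilde\mu(\{y:s/2\le|y-x|<s\})$. Then
\[
E_1\le C+2\int_{B_1}\sum_sq_s\,d\tilde\mu,\qquad\int_{B_1}\sum_sq_s^2\,d\tilde\mu\le4P.
\]
If $q_s=0$ or $q_s\ge1/\e$, then $q_s\le\e q_s^2$. If $0<q_s<1/\e$, then $s>\e/\kappa$, because the atoms of $\tilde\mu$ have mass $1/\kappa$. There are at most $C\log(2+\kappa/\e)$ such scales. Hence
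\[
E_1\le8\e P+C\e^{-1}\log(2+\kappa/\e).
\]
We integrate over $I$, use Step 2, and take the supremum over $z$. For $\e\le c$ the term $C\e\E(I)$ is absorbed by the left-hand side.
\end{proof}

\begin{proof}[Proof of the local laws in Theorem~\ref{th:det}]
Suppose that $\mu_{t_0}$ is $\ell$-close to $\rho_{t_0}$, with $\delta:=3\ell\le\frac1{100}$, and that \eqref{standing} holds on $I=[t_0,t_1]$. For $r\in[2\ell,\frac14]$ we have $\eta_r\in C\B_{\max\{r,\delta\}}(0)$. We apply Proposition~\ref{prop:step} to the guiding curve that ends at an arbitrary point, and obtain
\[
\|\eta_r*\nu_{t_1}\|_\infty\le\frac\ell r\big(1+C|I|+C\E(I)\big).
\]
This is at most $2\ell/r$ if $|I|\le\tau(\ell)$, where
\[
\tau(\ell):=c\quad\text{if }d=2,\qquad\tau(\ell):=\frac c{\log(2+N\ell^3)}\quad\text{if }d=3.
\]
For $d=3$ we have used Proposition~\ref{prop:virial} with a small fixed $\e$. The conclusion is strictly stronger than the assumption \eqref{standing}. By continuity in time, $\mu_t$ is therefore $2\ell$-close to $\rho_t$ on $[t_0,t_0+\tau(\ell)]\cap[0,T]$.

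We iterate with $\ell,2\ell,4\ell,\dots$ For $d=2$ a bounded number of steps covers $[0,T]$. For $d=3$ the first $n$ steps cover a time of at least
\[
\sum_{j=0}^{n-1}\frac c{\log k+3j}\ge\frac c3\log\Big(1+\frac{3n}{\log k}\Big),
\]
so $n\le C\log k$ steps suffice, and $2^n\le k^C$. If the scale exceeds $\frac1{300}$ during the iteration, the assertion is empty for large $C$.
\end{proof}

\section{The motion of a single particle}

We now show that every particle stays near a guiding curve. In the plane this follows from a lemma that uses only the antisymmetry and the size of the forces.

\begin{lemma}\label{lem:exit}
For every $\theta>0$ there are $M,c_\theta>0$ with the following property. Let $y_1,\dots,y_N$ be absolutely continuous curves in $\T^2$. Let $f_{ij}(t)=-f_{ji}(t)$ be vectors with $|f_{ij}|\le q/|y_i-y_j|$, and $f_{ij}=0$ when $y_i=y_j$. Let $R\le\frac1{10}$, $V\ge0$, $q>0$ and $n\ge1$ be real numbers. Assume that, on some time interval, $B_{4R}(p)$ always contains at most $n$ of the curves, and that almost everywhere
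\[
\Big|\dot y_i-\sum_{j:\,|y_j-y_i|<R}f_{ij}\Big|\le V\qquad\text{whenever }y_i\in B_{2R}(p).
\]
Then, within this interval, a curve needs at least the time
\[
\tau(n,R,V):=\frac{c_\theta\,n^{-\theta}R}{V+Mqn/R}
\]
to travel from $p$ to $\partial B_R(p)$.
\end{lemma}

\begin{proof}
We choose an integer $M$ with $(M/3)^\theta\ge4608$, and argue by induction on the least integer $J\ge1$ such that $n<(M/3)^J$. Suppose that a curve makes the journey during $[t_0,t_1]$, with $t_1-t_0<\tau(n,R,V)$.

\emph{Step 1. Many annuli stay sparsely populated.} Let $h:=R/(24M)$. We divide $\{R/2<|y-p|<R\}$ into $M$ concentric open annuli of width $12h$. At least $M/2$ of them contain at most $2n/M$ curves at time $t_0$. We call these annuli \emph{light}.

For a light annulus, choose $\psi$ with values in $[0,1]$, supported in the annulus, equal to $1$ within distance $4h$ of its middle circle, and with $|\nabla^m\psi|\le Ch^{-m}$ for $m=1,2$. By antisymmetry,
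\[
\frac d{dt}\sum_i\psi(y_i)\le\frac{CnV}h+\frac12\sum_{|y_i-y_j|<R}(\nabla\psi(y_i)-\nabla\psi(y_j))\cdot f_{ij}
\le\frac{CnV}h+\frac{Cqn^2}{h^2}.
\]
The right-hand side is at most $C_1MnR^{-1}(V+Mqn/R)$, where $C_1$ is an absolute constant. We take $c_\theta:=1/(C_1M^2)$. Then, throughout $[t_0,t_1]$, at most $n':=3n/M$ curves lie within distance $4h$ of the middle circle. The travelling curve crosses this circle, so $n'\ge1$. For $J=1$ this is already a contradiction.

\emph{Step 2. Crossing the light annuli takes too long.} Let $p'$ be the point where the curve first meets the middle circle of a light annulus. On $[t_0,t_1]$ the hypotheses of the lemma hold with $(p,n,R,V)$ replaced by $(p',n',h,V')$, where $V':=V+qn/h$. By induction, the curve needs the time $\tau(n',h,V')$ to leave $B_h(p')$. It does so before it meets the next middle circle or $\partial B_R(p)$, so these periods are disjoint. Since $V'+Mqn'/h=V+96Mqn/R$, we obtain
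\[
t_1-t_0\ge\frac M2\,\tau(n',h,V')\ge\frac{(M/3)^\theta}{48\cdot96}\,\tau(n,R,V)\ge\tau(n,R,V),
\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:guide}
Assume \eqref{standing} on $[0,T]$, let $Y_t$ be the flow of $b$, and let $\bar\kappa:=2+\kappa$. For all $i$, all $t\in[0,T]$ and all $\theta>0$,
\[
|x_i(t)-Y_t(a_i)|\le\begin{cases}C_\theta\,\delta\bar\kappa^{\,\theta}&\text{if }d=2,\\ C\delta\bar\kappa^{\,7}&\text{if }d=3.\end{cases}
\]
\end{prop}

\begin{proof}
Let $z$ be the guiding curve with $z(t_0)=x_i(t_0)$. We claim that $|x_i-z|<\delta$ on $I=[t_0,t_1]$, provided that $|I|$ is at most a small multiple of $\bar\kappa^{-\theta}$ if $d=2$, and of $\bar\kappa^{-7}$ if $d=3$. The proposition follows by dividing $[0,T]$ into such intervals. Indeed, the flow of $b$ between any two times is $C$-Lipschitz, so each change of guiding curve contributes at most $C\delta$ to the final error.

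For $d=2$ we apply Lemma~\ref{lem:exit} to $y_j:=x_j-z$ and $f_{jl}:=K^{<\delta}(x_j-x_l)/N$, with $p=0$, $R=\delta$, $q=C/N$, $n=C\kappa$ and $V=C\delta$.

For $d=3$ we use the variables of \eqref{scaled}. Given $c_1>0$, Proposition~\ref{prop:virial}, with $\e$ a small multiple of $\bar\kappa^{-3}$, yields $c_2>0$ such that
\begin{equation}\label{small}
|I|+\E(I)\le c_1\bar\kappa^{-3}\qquad\text{if }|I|\le c_2\bar\kappa^{-7}.
\end{equation}
The ball $B_1$ contains at most $C\bar\kappa$ particles. Hence at time $t_0$ there is an empty spherical shell of thickness $c/\bar\kappa$ in $B_1\setminus B_{1/2}$, centred at the origin. Let $\psi\ge0$ be supported in this shell and equal to $1$ on its middle sphere, with $|\nabla^m\psi|\le C\bar\kappa^m$ for $m\le2$. By \eqref{scaled} and symmetrization,
\[
\frac d{dt}\int\psi\,d\tilde\mu\le C\bar\kappa^2(1+E_4).
\]
If $c_1$ is small, \eqref{small} gives $\int\psi\,d\tilde\mu<1/\kappa$ throughout $I$. Thus no particle reaches the middle sphere, and the claim follows.
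\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:det}]
Let $\delta$ be the scale $C\ell$ or $k^C\ell$ found in Section~\ref{sec:law}. If $\delta>\frac1{100}$, the bounds on $\D_N$ are trivial. Otherwise \eqref{b} and Gronwall's inequality give
\begin{equation}\label{YX}
|Y_t(a)-X_t(a)|\le C\delta\log(1/\delta)\qquad\text{for all }t\text{ and }a,
\end{equation}
and we conclude by Proposition~\ref{prop:guide}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:space}]
The upper bound follows from Lemma~\ref{lem:iid} and Theorem~\ref{th:det}. On the same event, \eqref{standing} holds on $[0,T]$ with $\log N\le\kappa\le(\log N)^C$.

For the lower bound, divide $\T^3$ into $n\le N^{3/2}$ equal cubes of side at most $2N^{-1/2}$. By Maclaurin's inequality, the probability that all the $a_i$ lie in different cubes is at most $\prod_{j<N}(1-j/n)$, which tends to zero. We may thus assume that $|a_i-a_j|\le CN^{-1/2}$ for some $i\ne j$. Then $|X_t(a_i)-X_t(a_j)|\le CN^{-1/2}$ for all $t$.

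Let $I:=[0,c_2\bar\kappa^{-7}]$ and $\lambda:=\max_I|x_i-x_j|/\delta$. On $I$ the particle $x_i$ stays within distance $\delta$ of a guiding curve. Hence, if $\lambda<1$, the pair $(i,j)$ alone gives $\E(I)\ge|I|/(\kappa^2\lambda)$. By \eqref{small}, $\lambda\ge c\bar\kappa^{-9}$. The two particles therefore separate to a distance $N^{-1/3}(\log N)^{-C}$, while their characteristics remain $CN^{-1/2}$ apart.
\end{proof}

\section{The sharp constant in the plane}

In this section $d=2$ and the $a_i$ are independent with density $\rho_0$. We set
\[
\delta:=C_2\sqrt{\frac{\log N}N},\qquad L:=\frac{(\log N)^3}{\sqrt N},\qquad\gamma_N:=\frac{\log N}{\sqrt N},\qquad Z_t:=Y_t-X_t.
\]
By Theorem~\ref{th:det}, if $C_2$ is large then \eqref{standing} holds on $[0,T]$ on the event of Lemma~\ref{lem:iid}. All estimates on the dynamics below are made on this event. Proposition~\ref{prop:guide} with $\theta=\frac14$ gives
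\begin{equation}\label{reduce}
\D_N(t)=\max_i|Z_t(a_i)|+o(\gamma_N),\qquad\text{uniformly in }t.
\end{equation}
By \eqref{b} and \eqref{YX},
\begin{equation}\label{Zlip}
|Z_t(a)|\le C\delta\log N,\qquad|Z_t(a)-Z_{t'}(a')|\le C|a-a'|+C\delta\log N\,|t-t'|.
\end{equation}

\subsection{Linearization}
We define
\[
h_{t,a}(y):=H_{t,a}(a-y)\,\mathbf 1_{\{L<|a-y|\le1/8\}}.
\]

\begin{prop}\label{prop:lin}
There are deterministic functions $R_{t,a}$, with $\|R_{t,a}\|_2\le C$ and $\|R_{t,a}\|_\infty\le C/L$, such that
\[
Z_t(a)=\int(h_{t,a}+R_{t,a})\,d\nu_0+o(\gamma_N),\qquad\text{uniformly in }t\text{ and }a.
\]
\end{prop}

\begin{proof}
The proof is split into four steps. We use the Littlewood--Paley blocks $\Delta_j$, $j\ge0$, and the Besov norms $\|\phi\|_{(p)}:=\sum_j2^{jp}\|\Delta_j\phi\|_1$. For $p>0$, multiplication by a smooth function and composition with a smooth diffeomorphism are bounded in these norms \cite[Sections 4.2 and 4.3]{Triebel}.

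\emph{Step 1. Linearization of the flow.} By \eqref{far}, $b=u+K^{>L}*\nu+O(\delta\log\log N)$, and $K^{>L}*\nu$ has Lipschitz constant $C\delta/L$. In view of \eqref{Zlip},
\[
\dot Z_t(a)=\nabla u(X_t(a))Z_t(a)+K^{>L}*\nu_t(X_t(a))+O(\delta\log\log N).
\]
Since $\dot F_t=\nabla u(X_t(a))F_t$, Duhamel's formula gives
\begin{equation}\label{duhamel}
Z_t(a)=\int_0^tF_tF_s^{-1}\Big(\int\phi^{s}\,d\nu_s\Big)ds+o(\gamma_N),\qquad\phi^{s}:=K^{>L}(X_s(a)-\cdot).
\end{equation}

\emph{Step 2. The dual equation.} We have $\|K^{<r}\|_1\le Cr$ and $\|\nabla^mK^{>r}\|_1\le C_mr^{1-m}$ for $m\ge2$. Splitting the kernels at $r\sim2^{-j}$ we obtain
\[
\|\Delta_jK\|_1\le C2^{-j},\qquad\|\Delta_jK^{>L}\|_1\le C\min\{2^{-j},2^{-6j}L^{-5}\}.
\]
The first bound shows that $\A$ is bounded on $L^2$ and in $\|\cdot\|_{(p)}$ for $p>1$. Hence the equation
\begin{equation}\label{dual}
\mathcal L\phi:=\partial_\tau\phi+u\cdot\nabla\phi+\A\phi=0
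\end{equation}
is well posed on $[0,T]$, with solution operators that are uniformly bounded in these norms. Let $\phi^s_\tau$, $0\le\tau\le s$, be the solution, taken componentwise, with $\phi^s_s=\phi^s$. The second bound gives
\begin{equation}\label{besov}
\|\phi_\tau^s\|_\infty\le C\|\phi^s_\tau\|_{(2)}\le C/L,\qquad\|\phi^s_\tau\|_{(5)}\le C/L^4.
\end{equation}

\emph{Step 3. The quadratic term is negligible.} If $r<\delta$, then $\B_r(z)\subset(\delta/r)^5\B_\delta(z)$. Thus \eqref{Q2} gives
\[
|Q(\phi)|\le C\log N\,\big((\delta/r)^2+(\delta/r)^5\big)\qquad\text{for all }r\le\tfrac14\text{ and }\phi\in\B_r(z).
\]
For a general smooth $\phi$, a partition of unity at scale $r=2^{-j-2}$ writes $\Delta_j\phi=\sum_lc_l\phi_l$ with $\phi_l\in\B_r(z_l)$. By the embedding $W^{6,1}\subset C^3$ on discs and the frequency localization,
\[
\sum_l|c_l|\le C\sum_{m\le6}r^m\|\nabla^m\Delta_j\phi\|_1\le C\|\Delta_j\phi\|_1 .
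\]
Therefore $|Q(\phi)|\le C\log N\,(\delta^2\|\phi\|_{(2)}+\delta^5\|\phi\|_{(5)})$. By \eqref{weak} and \eqref{besov},
\begin{equation}\label{back}
\int\phi^s\,d\nu_s=\int\phi^s_0\,d\nu_0+O\Big(\frac{\delta^2\log N}L\Big)=\int\phi^s_0\,d\nu_0+o(\gamma_N).
\end{equation}

\emph{Step 4. Freezing the coefficients.} Let $\omega(D)$ be the Fourier multiplier on $\R^2$ with symbol $\omega$, and let $A_\tau:=\nabla u(X_\tau(a))$. We consider
\begin{equation}\label{frozen}
\partial_\tau G+(A_\tau w)\cdot\nabla G-\bar\rho_\tau\,\omega(D)G=0,\qquad G_s=K_0.
\end{equation}
This equation says that the Fourier transform $\hat g_\tau$ of $w\mapsto G_\tau(F_\tau w)$ satisfies $\partial_\tau\hat g_\tau=\bar\rho_\tau\,\omega(F_\tau^{-T}\xi)\hat g_\tau$. Hence it has a solution $G_\tau=G^s_\tau$ that is homogeneous of degree $-1$ and smooth on $S^1$, uniformly in $\tau$, $s$ and $a$. Comparison with \eqref{def:H} shows that
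\begin{equation}\label{HG}
H_{t,a}=\int_0^tF_tF_s^{-1}G^s_0\,ds.
\end{equation}
Let $\beta:=\chi(8\,\cdot)-\chi(\cdot/L)$ and $\psi_\tau(y):=(\beta G_\tau)(w)$, where $w=X_\tau(a)-y$. We claim that
\begin{equation}\label{approx}
\|\mathcal L\psi_\tau\|_2\le C.
\end{equation}
We write $\approx$ for equality up to terms bounded in $L^2$, and we treat each component of $G$ separately.

First, $u(X_\tau(a))-u(y)=A_\tau w+O(|w|^2)$ and $\|\nabla\beta\|_2\le C$. Therefore
\[
\partial_\tau\psi+u\cdot\nabla\psi\approx\beta\,\big(\partial_\tau G+(A_\tau w)\cdot\nabla G\big).
\]

Next, $(\rho_\tau-\bar\rho_\tau)\nabla\psi=O(1/|w|)$ is bounded in $L^{3/2}$, and $K\in L^{6/5}$. By Young's inequality we may replace $\rho_\tau$ by $\bar\rho_\tau$ in $\A\psi$. Since $\|\beta G\|_1\le C$, we may also replace $K$ by $\chi(4\,\cdot)K_0$, the difference being smooth. The resulting convolution is supported in $B_{3/8}$ and can be regarded as a function on $\R^2$. There we may remove the cut-off, because $\Div((1-\chi(4\,\cdot))K_0)\in L^2(\R^2)$. This gives
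\[
\A\psi\approx-\bar\rho_\tau\,\omega(D)(\beta G).
\]

Finally, $\widehat{\chi G}=(2\pi)^{-2}\hat\chi*\hat G$ is bounded and equals $\hat G+O(|\xi|^{-2})$ at infinity. The same is true with $\omega(D)G$ in place of $G$. Thus $\omega(D)(\chi G)-\chi\,\omega(D)G$ is bounded in $L^2(\R^2)$. By homogeneity, its norm does not change when $\chi$ is dilated. Hence $\omega(D)(\beta G)\approx\beta\,\omega(D)G$, and \eqref{approx} follows from \eqref{frozen}.

The difference $\phi^s-\psi_s$ is uniformly bounded. By \eqref{approx} and the $L^2$ bound for \eqref{dual}, $\|\phi^s_0-\psi_0\|_2\le C$. We set
\[
R_{t,a}:=\int_0^tF_tF_s^{-1}\phi_0^s\,ds-h_{t,a}.
\]
Since $(\beta H_{t,a})(a-\cdot)\approx h_{t,a}$, identity \eqref{HG} gives $\|R_{t,a}\|_2\le C$, while \eqref{besov} gives $\|R_{t,a}\|_\infty\le C/L$. The proposition follows from \eqref{duhamel} and \eqref{back}.
\end{proof}

\subsection{The maximum of the linear field}
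If $f$ is a deterministic function with $\|f\|_\infty\le C/L$, and $\lambda>0$ is bounded, then for large $N$ Bernstein's inequality gives
\begin{equation}\label{bern}
\PP\Big(\Big|\int f\,d\nu_0\Big|\ge\lambda\gamma_N\Big)\le2\exp\Big(-\frac{\lambda^2(\log N)^2}{1+2\int f^2\rho_0}\Big).
\end{equation}
In particular, $\int R_{t,a}\,d\nu_0=o(\gamma_N)$ in probability, uniformly over any deterministic set of at most $N^C$ pairs $(t,a)$. Moreover, by homogeneity and the smoothness of $\rho_0$,
\begin{equation}\label{var}
\int_{\{r<|a-y|\le r'\}}(e\cdot h_{t,a})^2\rho_0\,dy=v(t,a,e)\log\frac{r'}r+O(1)\qquad\text{for }L\le r\le r'\le\tfrac18.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:plane}]
\textbf{Upper bound.} Fix $\e>0$. By \eqref{bern} and \eqref{var} there is $c_\e>0$ such that, for large $N$ and all $t$, $a$, $e$,
\[
\PP\Big(e\cdot\int h_{t,a}\,d\nu_0\ge(\sigma(t)+\e)\gamma_N\Big)\le N^{-1-c_\e}.
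\]
We take a union bound over a net of mesh $N^{-1/2}$ in $a$, of mesh $1/\log N$ in $t$, and of mesh $\e$ in $e$. Then we use Proposition~\ref{prop:lin}, \eqref{Zlip}, \eqref{reduce}, and the continuity of $\sigma$. We find that, with probability tending to one,
\begin{equation}\label{upper}
\D_N(t)\le(\sigma(t)+C\e)\gamma_N\qquad\text{for all }t\in[0,T].
\end{equation}

\medskip\noindent
\textbf{Lower bound.} Fix $t$ with $\sigma(t)>0$, and let $0<\lambda<\sigma(t)$. We choose a unit vector $e$ and a closed square $U$ such that $\min_{a\in U}v(t,a,e)>\lambda^2$. In particular $\rho_0>0$ on $U$. For a fixed integer $J\ge6$ we set $r_j:=N^{-j/(2J)}$ and $\mathcal N:=U\cap r_{J-1}\Z^2$, and we define
\[
f_{a,j}(y):=e\cdot h_{t,a}(y)\,\mathbf 1_{\{r_j<|a-y|\le r_{j-1}\}}\quad(5\le j\le J-1),\qquad f_a:=\sum_{j=5}^{J-1}f_{a,j}.
\]
Then
\begin{equation}\label{fbounds}
\|f_a\|_\infty\le CN^{\frac12-\frac1{2J}},\qquad\|f_a\|_1\le CN^{-2/J}.
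\end{equation}

\emph{Step 1. Poissonization.} We extend $(a_i)$ to an infinite independent sequence, and let $N'$ be an independent Poisson variable with mean $N$. The points $a_1,\dots,a_{N'}$ form a Poisson process of intensity $N\rho_0$. Let
\[
\xi_{a,j}:=\frac1{\sqrt N}\Big(\sum_{i\le N'}f_{a,j}(a_i)-N\int f_{a,j}\rho_0\Big),\qquad
\Omega_{a,j}:=\Big\{\xi_{a,j}>\frac\lambda J\log N\Big\},
\]
and let $\Omega_a:=\bigcap_j\Omega_{a,j}$. For fixed $s\in\R$, \eqref{var} and \eqref{fbounds} give, uniformly in $a$,
\[
\log\mathbb E\exp(s\xi_{a,j})=N\int\Big(\exp\Big(\frac{sf_{a,j}}{\sqrt N}\Big)-1-\frac{sf_{a,j}}{\sqrt N}\Big)\rho_0=\Big(\frac{s^2v(t,a,e)}{4J}+o(1)\Big)\log N.
\]
We apply the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} along any convergent sequence of points $a\in U$. It shows that $\xi_{a,j}/\log N$ satisfies a large deviation principle with speed $\log N$ and rate function $x\mapsto Jx^2/v$, where $v$ is evaluated at the limit point. Since $v>\lambda^2$ and $U$ is compact, for large $N$
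\begin{equation}\label{onepoint}
\PP(\Omega_{a,j})\ge N^{-1/J}\qquad\text{for all }a\in U\text{ and all }j.
\end{equation}

\emph{Step 2. The second moment.} Events that depend on disjoint regions are independent. For $a,a'\in\mathcal N$ we estimate the ratio
\[
\pi(a,a'):=\frac{\PP(\Omega_a\cap\Omega_{a'})}{\PP(\Omega_a)\PP(\Omega_{a'})}.
\]
The constants in this step may depend on $U$ and $J$.

If $|a-a'|>2r_4$, then $\pi=1$.

Suppose that $2r_p<|a-a'|\le2r_{p-1}$, with $5\le p\le J-1$. The events $\Omega_{a',j}$ with $j>p$ depend only on the points in $\overline B_{r_p}(a')$. Among the annuli around $a$, this disc can meet only those with indices $p$ and $p-1$. We discard these at most two conditions from $\Omega_a$, and the $p-4$ conditions with $j\le p$ from $\Omega_{a'}$. The remaining conditions are independent, so \eqref{onepoint} gives $\pi\le N^{(p-2)/J}$. Such pairs form a fraction at most $CN^{-(p-1)/J}$ of all pairs.

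If $|a-a'|\le2r_{J-1}$, then $\pi\le1/\PP(\Omega_{a'})\le N^{(J-5)/J}$. Such pairs form a fraction at most $CN^{-(J-1)/J}$.

It follows that the variable $(\#\mathcal N)^{-1}\sum_a\mathbf 1_{\Omega_a}/\PP(\Omega_a)$, which has mean one, has variance at most $CN^{-1/J}$. Hence, with probability tending to one, some $a\in\mathcal N$ satisfies
\[
\sum_j\xi_{a,j}>\lambda(1-5/J)\log N.
\]

\emph{Step 3. Return to the particles.} With probability tending to one, $|N'-N|\le\sqrt N\log N$. In this case
\[
\Big|\sum_j\xi_{a,j}-\sqrt N\int f_a\,d\nu_0\Big|\le\sum_{|i-N|\le\sqrt N\log N}\frac{|f_a(a_i)|}{\sqrt N}.
\]
By \eqref{fbounds}, the sum on the right has mean $o(1)$, and its terms are independent and at most $CN^{-1/(2J)}$. By Chernoff's bound it exceeds $1$ with probability at most $\exp(-cN^{1/(2J)})$. We may thus assume that it is at most $1$ for all $a\in\mathcal N$.

By \eqref{var}, the omitted scales satisfy $\int(e\cdot h_{t,a}-f_a)^2\rho_0\le CJ^{-1}\log N$ for large $N$, with $C$ independent of $J$. By \eqref{bern}, with probability tending to one they contribute at most $CJ^{-1/2}\gamma_N$ for all $a\in\mathcal N$. Proposition~\ref{prop:lin} now yields a point $a\in\mathcal N$ with
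\[
|Z_t(a)|\ge(\lambda-CJ^{-1/2})\gamma_N.
\]
Since $\mu_0$ is $\delta$-close to $\rho_0$ and $\rho_0>0$ on $U$, we have $\eta_r*\mu_0(a)>0$ when $r$ is a large fixed multiple of $\delta$. So some $a_i$ lies within distance $O(\delta)=o(\gamma_N)$ of $a$. By \eqref{Zlip} and \eqref{reduce}, with probability tending to one,
\[
\D_N(t)\ge(\lambda-CJ^{-1/2})\gamma_N .
\]
Letting $J\to\infty$ and $\lambda\to\sigma(t)$, and recalling \eqref{upper}, we obtain the first assertion of the theorem. The second follows from \eqref{upper} and from the first assertion at a maximum point of $\sigma$.
\end{proof}

\end{document}
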